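\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[left=3cm,top=3cm,right=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{corun}{Corollary}

\numberwithin{equation}{section}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qbar}{\overline{\qq}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Hb}{\overline{H}}
\DeclareMathOperator{\divisor}{div}
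\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Vor}{Vor}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}

\subjclass[2020]{11G10, 11G50, 14G40, 14K25}

\begin{document}

\title[A polynomial height gap for theta divisors]{A height gap for theta divisors, polynomial in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the theta divisor of an indecomposable principally polarized abelian variety $A$ of dimension $g\geq 2$ over $\qbar$ has N\'eron--Tate height at least $10^{-4}g^{-7}\max\{1,\h_F(A)\}$, where $\h_F(A)$ is the stable Faltings height. For theta divisors this makes the gap principle of Gao, Ge and K\"uhne explicit, with a constant that is polynomial in the dimension. For large Faltings height the exponent $7$ improves to $2$, and we give examples showing that it cannot be lowered below $3/2$.
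\end{abstract}

\maketitle

\section{Introduction}

Consider a principally polarized abelian variety $(A,\lambda)$ of dimension $g$ over $\qbar$, represented by a symmetric theta divisor $\varTheta$, and write $L=\oo_A(\varTheta)$. Two heights are attached to these data: the \emph{stable Faltings height} $\h_F(A)$, and the \emph{N\'eron--Tate height} $\h'_L(\varTheta)$ of the cycle $\varTheta$. It is convenient to put
\[ \h^*_F(A)=\h_F(A)+g\log(\pi\sqrt2) \, . \]

Extending work of Autissier \cite{aut} and Hindry, de Jong and Shokrieh \cite{djs} wrote the difference $\h_F^*(A)-2g\,\h'_L(\varTheta)$ as a sum of non-negative local terms. In particular,
\begin{equation}\label{eq:upper}
0\leq \h'_L(\varTheta)\leq \frac{\h_F^*(A)}{2g} \, .
\end{equation}
This paper is about inequalities in the opposite direction. Some hypothesis is needed, because $\h'_L(\varTheta)$ vanishes for every product of elliptic curves. We assume that $g\geq2$ and that $(A,\lambda)$ is \emph{indecomposable}, which is to say that $\varTheta$ is irreducible.

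David and Philippon \cite{dp02} gave explicit positive lower bounds for N\'eron--Tate heights of subvarieties. These bounds decrease as the height of $A$ grows, and in \cite{dp07} they conjectured bounds that grow linearly instead. After the work of Dimitrov, Gao and Habegger \cite{dgh} and K\"uhne \cite{ku} on curves, linear growth was established by Gao, Ge and K\"uhne \cite{ggk}. Their \emph{new gap principle} yields a constant $c(g)>0$ such that
\begin{equation}\label{eq:gap}
\h'_L(\varTheta)\geq c(g)\,\max\{1,\h_F(A)\} \, .
\end{equation}
Lin, Lu and Yap \cite{lly} have found another proof, by means of ultraproducts. In their study of logarithmic equidistribution of torsion points, de Jong, Laga and Shokrieh \cite{djls} use an inequality of this kind to obtain a Northcott property.

Neither \cite{ggk} nor \cite{lly} gives a value for $c(g)$. For Jacobians more is known, since by \cite{dj} the height $\h'_L(\varTheta)$ is then a combination of Zhang's invariants of the curve, and these are estimated in \cite{ci,yu,yyz,wi26}. For general principally polarized abelian varieties we know of no explicit value of $c(g)$ in the literature. Note that $\varTheta$ has degree $g!$, so that even a gap principle with polynomial dependence on the degree would allow $c(g)$ to decay faster than exponentially.

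\subsection{Main results}
We show that $c(g)$ decays only polynomially. Our main result is the following converse to \eqref{eq:upper}.

\begin{mainthm}\label{thm:A}
Let $(A,\lambda)$ be an indecomposable principally polarized abelian variety of dimension $g\geq2$ over $\qbar$. Then
\[ \h'_L(\varTheta)\geq \frac{\h_F^*(A)}{4g(3g+7)}-7g \, . \]
\end{mainthm}

For small Faltings heights we complement this by an absolute bound.

\begin{mainthm}\label{thm:B}
Under the same assumptions,
\[ \h'_L(\varTheta)\geq \frac{1}{16\,g\,(g+1)^3} \, . \]
\end{mainthm}

\subsection{The gap principle}
Theorem~\ref{thm:B} gives $7g\leq 378\,g^5\,\h'_L(\varTheta)$, and we have $4g(3g+7)\leq 26g^2$. So Theorem~\ref{thm:A} gives $\h_F^*(A)\leq 26\cdot379\,g^7\,\h'_L(\varTheta)$, and we arrive at \eqref{eq:gap} with $c(g)=10^{-4}g^{-7}$.

\begin{corun}
Let $(A,\lambda)$ be an indecomposable principally polarized abelian variety of dimension $g\geq2$ over $\qbar$. Then
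\begin{equation}\label{eq:cor}
\frac{\max\{1,\h_F^*(A)\}}{10^4\,g^7}\leq \h'_L(\varTheta)\leq\frac{\h_F^*(A)}{2g} \, .
\end{equation}
\end{corun}

The essential minimum of $\varTheta$ is at least $\h'_L(\varTheta)$, by \cite[Theorem~1.10]{zhsmall}. Hence the points of $\varTheta(\qbar)$ whose N\'eron--Tate height is at most half the left-hand side of \eqref{eq:cor} are not Zariski dense in $\varTheta$.

\subsection{The exponent}
Denote by $c_\infty(g)$ the lower limit of $\h'_L(\varTheta)/\h_F(A)$ as $\h_F(A)\to\infty$, where $(A,\lambda)$ is indecomposable of dimension $g$. Theorem~\ref{thm:A} shows that $c_\infty(g)\geq 1/(12g^2+28g)$. In view of \eqref{eq:upper} one might expect the true order of $c_\infty(g)$ to be $1/g$. This is not so.

\begin{mainthm}\label{thm:C}
If $g$ is divisible by $8$, then $c_\infty(g)\leq\frac{\sqrt3}{4}\,g^{-3/2}$.
\end{mainthm}

We do not determine where between $3/2$ and $2$ the optimal exponent lies. Our method also makes essential use of the fact that the divisor defines a principal polarization, and we make no claim about other subvarieties.

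\subsection{Method of proof}
The local term of \cite{djs} at a non-archimedean place is the second moment of a Voronoi polytope. At a complex place it is close to such a moment. To prove Theorem~\ref{thm:A} we must show that these moments add up to noticeably less than $\h_F^*(A)$.

We equip $L$ with a second adelic metric, built from the Voronoi decompositions, and call the result $\Gb$. The theta function is small for this metric, and so are its first derivatives along $\varTheta$. This bounds the intersection number $\Gb^3\Lb^{g-2}$ from below in terms of the Faltings height. Here we use Xiao's method for slope inequalities \cite{xi}, together with the semistability of the tangent sheaf of $\varTheta$. On the other hand, $\Gb^3\Lb^{g-2}$ can be computed from the faces of codimension at most two of the Voronoi polytopes. A doubling argument shows that the faces of codimension two contribute a definite excess, and this excess is the source of the gap.

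Theorem~\ref{thm:B} comes from the arithmetic Hodge index theorem on $\varTheta\times\varTheta$. For curves, the use of the Hodge index theorem on self-products is due to Zhang \cite{zhgs} and was developed by Wilms \cite{wi22}. The archimedean invariant that arises there is bounded from below in \cite{yyz,wi26}.

\subsection{Structure of the paper}
Section~\ref{sec:heights} collects the results on heights that we quote. Section~\ref{sec:voronoi} contains the convex geometry. The local estimates are proved in Sections~\ref{sec:nonarch} and~\ref{sec:arch}, and in Section~\ref{sec:metric} they are assembled into the metric $\Gb$. Section~\ref{sec:gauss} gives the lower bound coming from the Gauss map. Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C} are proved in Sections~\ref{sec:proofA}, \ref{sec:proofB} and~\ref{sec:proofC}.

\subsection*{Notation and terminology}
From now on $(A,\lambda)$ is indecomposable of dimension $g\geq2$. We fix a rigidification of $L$ and a section $s$ with $\divisor s=\varTheta$. We work over a totally imaginary number field $k$ over which these data are defined and over which $A$ has split semistable reduction. The field $k$ may be enlarged at will.

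The symbol $M(k)$ stands for the union of the set $M(k)_0$ of finite places and the set $M(k)_\infty$ of all $[k:\qq]$ complex embeddings. At a complex embedding we use the usual absolute value. At a finite place, the absolute value of a uniformizer is the inverse of the cardinality of the residue field. Choices at complex embeddings are made compatibly with complex conjugation. We write $A_v^\an$ for the complex or Berkovich analytic space at $v$, and $\|\cdot\|_v$ for the canonical metric on $L$. The resulting adelic line bundle is denoted by $\Lb$.

All arithmetic intersection numbers are divided by $[k:\qq]$. Tensor products of adelic line bundles are written additively. We put $\rd\rd^c=\frac{i}{\pi}\partial\bar\partial$.

\section{Heights}\label{sec:heights}

\subsection{Adelic intersections}
We use Zhang's adelic intersection theory \cite{zhsmall}. Let $Z$ be an integral projective variety of dimension $d$ over $k$. Let $\Lb_0$ be an integrable adelic line bundle on $Z$, and let $\Lb_1,\dots,\Lb_d$ be semipositive ones. For a non-zero global section $t$ of $L_0$, the induction formula of Chambert-Loir and Thuillier \cite[Th\'eor\`eme~4.1]{clt} reads
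\[ \langle \Lb_0\cdots\Lb_d\,|\,Z\rangle=\langle \Lb_1\cdots\Lb_d\,|\divisor t\rangle-\frac1{[k:\qq]}\sum_{v}\int_{Z_v^\an}\log\|t\|_{\Lb_0,v}\;c_1(\Lb_1)_v\cdots c_1(\Lb_d)_v \, . \]
For $d=0$ the first term on the right is zero. The measures here are positive, of total mass $(L_1\cdots L_d\cdot Z)$. So if $\|t\|_{\Lb_0,v}\leq c_v$ for all $v$, with $c_v=1$ for almost all $v$, then
\begin{equation}\label{eq:small}
\langle \Lb_0\cdots\Lb_d\,|\,Z\rangle\geq\langle \Lb_1\cdots\Lb_d\,|\divisor t\rangle-\frac{(L_1\cdots L_d\cdot Z)}{[k:\qq]}\sum_v\log c_v \, .
\end{equation}

The adelic line bundle $\Lb$ is nef and satisfies $\Lb^{g+1}=0$. In particular $\langle\Lb^{d+1}|\,Z\rangle\geq0$ for every effective cycle $Z$ of dimension $d$ on $A$. By definition,
\begin{equation}\label{eq:defNT}
\langle\Lb^g\,|\,\varTheta\rangle=g\cdot g!\cdot\h'_L(\varTheta) \, .
\end{equation}

\subsection{The Faltings height}
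Let $\mu_v=c_1(\Lb)_v^g/g!$ be the canonical probability measure on $A_v^\an$. Let $S_v$ be the supremum norm of $s$ if $v\in M(k)_0$, and its $L^2$-norm with respect to $\mu_v$ if $v\in M(k)_\infty$. Put
\[ I_v=\log S_v-\int_{A_v^\an}\log\|s\|_v\,\rd\mu_v\geq0 \, . \]

\begin{thm}[de Jong--Shokrieh]\label{thm:djs}
We have
\[ \h_F^*(A)=2g\,\h'_L(\varTheta)+\frac2{[k:\qq]}\sum_v I_v=\frac{2}{[k:\qq]}\sum_v\log S_v \, . \]
\end{thm}

The first equality is \cite[Theorem~A]{djs}. The second one follows from \cite[Theorem~14.1]{djs}. Together they amount to a form of the key formula of Moret-Bailly and Bost.

\subsection{Heights of derivations}
We put norms on the space $\Lie(A)$ of invariant derivations. At a finite place we take the norm whose unit ball is the Lie algebra of the N\'eron model. At a complex embedding we take the hermitian Riemann form of $\lambda$. For non-zero $\partial\in\Lie(A)$ we set
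\[ \h(\partial)=\frac{1}{[k:\qq]}\sum_v\log\|\partial\|_v \, . \]
As $A$ is semistable, this number does not change when $k$ is enlarged.

\begin{lem}\label{lem:siegel}
There is a basis $\partial_1,\dots,\partial_g$ of $\Lie(A)\otimes\qbar$ such that
\[ \h(\partial_1)\leq\dots\leq\h(\partial_g) \qquad\text{and}\qquad \sum_{i=1}^g\h(\partial_i)\leq \h_F(A)+\frac g2\log g \, . \]
\end{lem}

\begin{proof}
The period lattices have covolume one, because $\lambda$ is principal. With Faltings' normalization $\|\alpha\|^2=2^{-g}|\int\alpha\wedge\bar\alpha|$, which is also that of \cite{djs}, the normalized Arakelov degree of $\Lie(A)$ is therefore $-\h_F(A)$. Zhang's theorem on successive minima \cite[Theorem~5.2]{zhpos}, applied to the space of lines in $\Lie(A)$, gives the absolute Siegel lemma: for each $\varepsilon>0$ there is a basis over $\qbar$ whose heights add up to at most $\h_F(A)+\frac g2\sum_{j=2}^g\frac1j+\varepsilon$. Finally, $\sum_{j=2}^g\frac1j<\log g$.
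\end{proof}

We fix such a basis and assume that it is defined over $k$. For $\partial\in\Lie(A)$, the derivative of $s$ in a local trivialization of $L$ becomes independent of the trivialization upon restriction to $\varTheta$. This defines a section $\partial s\in H^0(\varTheta,L)$. It is non-zero if $\partial\neq0$, since the stabilizer of an ample divisor is finite.

\section{Voronoi decompositions}\label{sec:voronoi}

In this section $V$ is a euclidean space of dimension $r\geq1$ with norm $|\cdot|$, and $\varLambda\subset V$ is a lattice. We write $\varSigma=V/\varLambda$ and let $\nu_0$ be the Haar probability measure on $\varSigma$. Put
\[ \psi(x)=\frac12\min_{u\in\varLambda}|x-u|^2 \, ,\qquad m=2\int_\varSigma\psi\,\rd\nu_0 \, . \]
So $m$ is the mean of $|x|^2$ over the Voronoi polytope $\Vor$ of the origin. We call $m$ the \emph{moment} of $\varSigma$. The following is well known; cf.\ \cite{gmr}.

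\begin{lem}\label{lem:covering}
We have $\psi\leq2m$ and $\vol(\varSigma)^2\leq(16m)^r$.
\end{lem}

\begin{proof}
The function $\delta=\sqrt{2\psi}$ satisfies $\delta(x)\leq\delta(y)+\delta(x-y)$. Taking $L^2$-norms with respect to $y$ gives $\delta(x)\leq2\sqrt m$. In particular $\Vor$ lies in a cube of side $4\sqrt m$.
\end{proof}

\subsection{Measures on faces}
For a face $F$ of the Voronoi decomposition of $V$, let $F^*$ be the dual Delaunay cell. It is the convex hull of the lattice points nearest to a point in the relative interior of $F$. The affine hulls of $F$ and $F^*$ are orthogonal and of complementary dimensions, and we denote their common point by $c_F$. Let $\vol_F$ be the Lebesgue measure on $F$. The periodic measures
\[ \nu_i=\frac1{\vol(\varSigma)}\sum_{\codim F=i}\vol(F^*)\,\vol_F \]
descend to $\varSigma$. For $i=0$ this agrees with our earlier notation. We introduce the \emph{facet moment}
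\[ w=\int_\varSigma|x-c_F|^2\,\rd\nu_1(x) \, , \]
where $F$ is the facet containing $x$.

For a facet $F$ of $\Vor$, the cell $F^*$ is the segment from $0$ to the lattice point $2c_F$. Let $\tilde\nu$ be the measure on $\partial\Vor$ that equals $|c_F|\vol_F/\vol(\varSigma)$ on $F$. Every $\varLambda$-orbit of facets contains exactly two facets of $\Vor$, so the image of $\tilde\nu$ in $\varSigma$ is $\nu_1$. Cutting $\Vor$ into pyramids, we find for continuous $\phi$ that
\begin{equation}\label{eq:polar}
\frac1{\vol(\varSigma)}\int_{\Vor}\phi=\int_{\partial\Vor}\int_0^1\phi(tx)\,t^{r-1}\,\rd t\,\rd\tilde\nu(x) \, .
\end{equation}

\begin{lem}\label{lem:faces}
We have
\[ \int_\varSigma\psi\,\rd\nu_1=\frac{r+2}2\,m \, ,\qquad \int_\varSigma\psi\,\rd\nu_2=\frac{(r-1)(r+2)}4\,m+\frac w2 \, . \]
\end{lem}

\begin{proof}
The first formula is \eqref{eq:polar} for $\phi=\psi$. The second is trivial for $r=1$, so let $r\geq2$.

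Let $E$ be a face of codimension two. The edges of the polygon $E^*$ are the segments $F^*$, where $F$ runs through the facets containing $E$. Let $n_{F,E}$ be the outer unit normal of $F$ along $E$. The outer unit normal of $E^*$ along $F^*$ is then $-n_{F,E}$. We compute the area of $E^*$ as a signed sum of triangles with apex $c_E$. This gives, for each $x\in E$,
\[ \vol(E^*)=\frac12\sum_{F\supset E}\vol(F^*)\,\langle c_E-c_F,n_{F,E}\rangle=\frac12\sum_{F\supset E}\vol(F^*)\,\langle x-c_F,n_{F,E}\rangle \, . \]
On a facet $F$ we have $\psi(x)=\frac12|x-c_F|^2+\text{const}$. The divergence theorem for the vector field $\psi(x)(x-c_F)$ on $F$ gives
\[ \sum_{E\subset F}\int_E\psi(x)\,\langle x-c_F,n_{F,E}\rangle=\int_F\bigl((r-1)\psi(x)+|x-c_F|^2\bigr) \, . \]
Multiply by $\vol(F^*)/(2\vol(\varSigma))$ and sum over the facets modulo $\varLambda$. We obtain $\int\psi\,\rd\nu_2=\frac{r-1}2\int\psi\,\rd\nu_1+\frac w2$, as required.
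\end{proof}

\subsection{A lower bound for the facet moment}
The next result says that the facets of a Voronoi polytope cannot be small on average, compared with the polytope itself.

\begin{prop}\label{prop:facet}
We have $w\geq\frac14(r-1)\,m$.
\end{prop}

\begin{proof}
Let $x$ lie on the facet $F$ of $\Vor$ and let $0\leq t\leq1$. We compare $2tx$ with the lattice points $0$ and $2c_F$. As $x-c_F$ is orthogonal to $c_F$, we get
\[ 2\psi(2tx)\leq4t^2\,|x-c_F|^2+4\min(t,1-t)^2\,|c_F|^2 \, . \]
Multiplication by $2$ preserves $\nu_0$, so the function $x\mapsto2\psi(2x)$ has mean $m$ on $\Vor$. Also, $\int|c_F|^2\,\rd\tilde\nu=(r+2)m-w$ by Lemma~\ref{lem:faces}. Thus \eqref{eq:polar} yields
\[ m\leq\frac{4w}{r+2}+4\beta_r\Bigl(m-\frac w{r+2}\Bigr) \, ,\qquad \beta_r=(r+2)\int_0^1t^{r-1}\min(t,1-t)^2\,\rd t \, . \]
We have $\beta_1=\frac14$ and $\beta_2=\frac16$. Replacing the minimum by $1-t$ shows that $\beta_r\leq 2/(r^2+r)$. Hence $\beta_r\leq1/(r+3)$ for all $r\geq1$, and
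\[ w\geq\frac{(r+2)(1-4\beta_r)}{4(1-\beta_r)}\,m\geq\frac{r-1}4\,m \, . \qedhere \]
\end{proof}

\subsection{Monge--Amp\`ere measures}
Call a continuous function $\phi$ on $\varSigma$ \emph{semiconcave} if $f(x)=\frac12|x|^2-\phi(x)$ is convex on $V$. In that case the Alexandrov measure $U\mapsto\vol(\partial f(U))/\vol(\varSigma)$, where $\partial f$ is the subdifferential, descends to a probability measure $\MA(\phi)$ on $\varSigma$.

For $0\leq t\leq1$ we have
\[ \tfrac12|x|^2-t\psi(x)=\tfrac{1-t}2|x|^2+t\max_{u\in\varLambda}\bigl(\langle x,u\rangle-\tfrac12|u|^2\bigr) \, . \]
So $t\psi$ is semiconcave. The subdifferential of this function at a relative interior point $x$ of a face $F$ is $(1-t)x+tF^*$. It follows that
\begin{equation}\label{eq:MA}
\MA(t\psi)=\sum_{i=0}^rt^i(1-t)^{r-i}\,\nu_i \, .
\end{equation}
Assume that $r\leq g$, and define real numbers $e_0,\dots,e_g$ by the identity
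\begin{equation}\label{eq:defe}
\int_\varSigma\psi\,\rd\MA(t\psi)=\sum_{j=0}^g\binom gj\,t^j(1-t)^{g-j}\,e_j \, .
\end{equation}

\begin{cor}\label{cor:energies}
We have
\[ e_0=\frac m2 \, ,\qquad e_1=\frac m2+\frac mg \, ,\qquad e_2\geq\frac m2+\frac mg+\frac m{4g} \, . \]
\end{cor}

\begin{proof}
Multiplying \eqref{eq:MA} by $(t+(1-t))^{g-r}$ gives $\binom gje_j=\sum_i\binom{g-r}{j-i}\int\psi\,\rd\nu_i$. Lemma~\ref{lem:faces} then yields the values of $e_0$ and $e_1$, as well as
\[ e_2=\frac m2+\frac mg+\frac{(g-r)\,m+w}{g(g-1)} \, . \]
By Proposition~\ref{prop:facet} the last numerator is at least $\frac14(g-1)m$.
\end{proof}

For $r=0$ we set $\psi=0$ and $m=0$, and the corollary remains true.

\section{Non-archimedean places}\label{sec:nonarch}

Let $v\in M(k)_0$. The canonical skeleton of $A_v^\an$ is a real torus $\varSigma_v$ of dimension at most $g$, and the polarization gives it a flat metric. We denote by $\psi_v$ and $m_v$ the function and the moment attached to $\varSigma_v$ in Section~\ref{sec:voronoi}.

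By \cite[Theorem~11.1]{djs} and its proof, the restriction of $\log S_v-\log\|s\|_v$ to the skeleton is a translate of $\psi_v$, and
\begin{equation}\label{eq:Ifinite}
2I_v=m_v \, .
\end{equation}
Let $\trop_v\colon A_v^\an\to\varSigma_v$ be the canonical retraction followed by this translation. We view functions on $\varSigma_v$ as functions on $A_v^\an$ by means of $\trop_v$. Thus $S_v\ee^{-\psi_v(x)}$ is the value of $\|s\|_v$ at the point of the skeleton to which $x$ retracts.

\begin{prop}\label{prop:boundfinite}
For $\partial\in\Lie(A)$ we have
\[ \|s\|_v\leq S_v\,\ee^{-\psi_v}\ \text{ on }A_v^\an \, ,\qquad \|\partial s\|_v\leq S_v\,\ee^{-\psi_v}\,\|\partial\|_v\ \text{ on }\varTheta_v^\an \, . \]
\end{prop}

\begin{proof}
We may assume that $\|\partial\|_v=1$. By continuity it suffices to check the inequalities at a point $x$ defined over a finite extension of $k_v$. After a further finite extension, with uniformizer $\varpi$, the point $x$ extends to a section of a semistable group scheme $\mathcal A$ with generic fiber $A$ on which $L$ has a cubical extension $\mathcal L$; see \cite[Lemma~2.2]{djs}.

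Let $e$ be a generator of $\mathcal L$ near this section. Write $s=\varpi^af\,e$, where $a$ is the multiplicity of $s$ along the component of the special fiber that the section meets. Then $f$ is regular near the section. By \cite[Propositions~10.2 and~10.3]{djs} we have $\|e(x)\|_v=1$, and $|\varpi|_v^a$ is the value of $\|s\|_v$ at the retraction of $x$. That is, $|\varpi|_v^a=S_v\ee^{-\psi_v(x)}$.

The derivation $\partial$ extends over $\mathcal A$. Hence $|f(x)|_v\leq1$ and $|(\partial f)(x)|_v\leq1$, which gives both inequalities.
\end{proof}

\begin{prop}[Gubler--Stadl\"oder]\label{prop:MAfinite}
Let $\phi$ be a semiconcave function on $\varSigma_v$. Then the metric $\ee^{\phi}\|\cdot\|_v$ on $L$ is semipositive, and
\[ \trop_{v,*}\bigl(c_1(L,\ee^{\phi}\|\cdot\|_v)^g\bigr)=g!\,\MA(\phi) \, . \]
\end{prop}

This is the description of semipositive toric metrics and their measures in \cite{gs}, applied to $A$ itself; see also \cite{gu}. For orientation, suppose that $f=\frac12|x|^2-\phi$ is rational and piecewise affine. The metric then comes from a Mumford model. The components of its special fiber are toric bundles over the abelian part of the reduction, and their degrees are a fixed multiple of the volumes of the subdifferentials of $f$. The multiple is determined by the total mass $g!$, and the general case follows by uniform approximation.

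\section{Complex places}\label{sec:arch}

Let $v\in M(k)_\infty$. In this section $\|\cdot\|$ is the norm on $\Lie(A_v^\an)$ given by the Riemann form $H$.

\subsection{Period matrices}
We need the following elementary piece of reduction theory.

\begin{lem}\label{lem:reduction}
The period lattice has a primitive lagrangian sublattice with a basis $u_1,\dots,u_g$ whose Gram--Schmidt orthogonalization satisfies $\|u_i^*\|^2\leq g$ for all $i$.
\end{lem}

\begin{proof}
In a hermitian space of dimension $j\leq g$, a lattice that is unimodular for $\operatorname{Im}H$ has covolume one. By Minkowski's theorem its shortest vector $u$ satisfies $\|u\|^2\leq\frac4\pi(j!)^{1/j}\leq\frac2\pi(g+1)\leq g$.

Let $u_1$ be a shortest period. The symplectic complement of $u_1$ is the orthogonal sum $\rr u_1\oplus(\cc u_1)^\perp$. The periods in it project onto a lattice in $(\cc u_1)^\perp$, with kernel $\zz u_1$, and this lattice is again unimodular for $\operatorname{Im}H$. Now proceed by induction and lift the vectors obtained.
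\end{proof}

Complete $u_1,\dots,u_g$ to a symplectic basis. This identifies $A_v^\an$ with $\cc^g/(\zz^g+\tau\zz^g)$ in such a way that the $u_i$ form the standard basis and $H$ has matrix $Y^{-1}$, where $Y=\operatorname{Im}\tau$. Put $\ell_i=\|u_i^*\|$, so that
\begin{equation}\label{eq:ell}
\ell_i^2\leq g \, ,\qquad \det Y=\prod_i\ell_i^{-2} \, .
\end{equation}
Let $\varSigma_v$ be the torus $\rr^g/\zz^g$ with the metric $|x|^2=2\pi\,{}^t\!xYx$, and let $\psi_v$ and $m_v$ be the associated function and moment. After translating the coordinate $z$ on $A_v^\an$ we have
\begin{equation}\label{eq:theta}
\frac{\|s(z)\|_v}{S_v}=\det(2Y)^{1/4}\,\ee^{-|x|^2/2}\,\Bigl|\sum_{n\in\zz^g}\exp(\pi i\,{}^t\!n\tau n+2\pi i\,{}^t\!nz)\Bigr| \, ,\qquad x=Y^{-1}\operatorname{Im}z \, .
\end{equation}
The $n$-th term of the series, multiplied by $\ee^{-|x|^2/2}$, has absolute value $\ee^{-|n+x|^2/2}$. We define $\trop_v\colon A_v^\an\to\varSigma_v$ by $z\mapsto x$ and use it to pull back functions, as before.

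\begin{lem}\label{lem:MAinfinite}
Proposition~\ref{prop:MAfinite} also holds for $v\in M(k)_\infty$.
\end{lem}

\begin{proof}
The metric $\ee^\phi\|\cdot\|_v$ has weight $\frac12|x|^2-\phi(x)$, a convex function of $\operatorname{Im}z$. If $\phi$ is smooth, its curvature is thus semipositive, with top power $g!\det(1-\nabla^2\phi)\,\mu_v$. In general we approximate $\phi$ uniformly by convolution. Both sides of the formula then converge weakly.
\end{proof}

\subsection{Upper bounds for the theta function}
We put
\[ B_v=g\log(10g+20m_v) \, . \]

\begin{prop}\label{prop:boundinfinite}
For $\partial\in\Lie(A)$ we have
\[ \|s\|_v\leq S_v\,\ee^{B_v-\psi_v}\ \text{ on }A_v^\an \, ,\qquad \|\partial s\|_v\leq S_v\,\ee^{B_v-\psi_v}\,\|\partial\|_v\ \text{ on }\varTheta_v^\an \, . \]
\end{prop}

\begin{proof}
Differentiation multiplies the $n$-th term of the series in \eqref{eq:theta} by $2\pi i\,{}^t\!n\partial$. At a zero of the series we may use the factor $2\pi i\,{}^t(n+x)\partial$ instead, and this has absolute value at most $\sqrt{2\pi}\,|n+x|\,\|\partial\|$. So it suffices to bound
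\[ T=\det(2Y)^{1/4}\sum_{u\in x+\zz^g}\max\{1,\sqrt{2\pi}\,|u|\}\,\ee^{-|u|^2/2} \]
by $\ee^{B_v-\psi_v(x)}$.

Let $R=g+2m_v\geq2$ and $t=g/R\leq1$. Lemma~\ref{lem:covering} gives $t\psi_v\leq g$ and $\det(2Y)\leq(16m_v/\pi)^g\leq(3R)^g$. For $u\in x+\zz^g$ we have
\[ \ee^{-|u|^2/2}\leq \ee^{-(1-t)\psi_v(x)}\,\ee^{-t|u|^2/2}\leq\ee^{g-\psi_v(x)}\,\ee^{-t|u|^2/2} \]
and
\[ \max\{1,\sqrt{2\pi}\,|u|\}\,\ee^{-t|u|^2/4}\leq\Bigl(\frac{4\pi}{\ee\,t}\Bigr)^{1/2}\leq(3R)^{1/2}\leq(3R)^{g/4} \, . \]
Next, ${}^t\!uYu$ is the sum over $i$ of $\ell_i^{-2}$ times the square of a linear form. The $i$-th form is the $i$-th coordinate of $u$ plus a combination of the earlier ones. We sum over one coordinate at a time, starting with the last. A Gaussian sum over a coset of $\zz$ is at most the maximum of the Gaussian plus its integral. Hence
\[ \sum_{u\in x+\zz^g}\ee^{-t|u|^2/4}\leq\prod_{i=1}^g\bigl(1+\ell_i\sqrt{2/t}\bigr)\leq\bigl(1+\sqrt{2R}\bigr)^g\leq\bigl(\tfrac32\sqrt{2R}\bigr)^g \, . \]
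Altogether $T\leq(\frac32\sqrt6\,\ee\,R)^g\,\ee^{-\psi_v(x)}$, and $\frac32\sqrt6\,\ee<10$.
\end{proof}

\subsection{An upper bound for $I_v$}
Proposition~\ref{prop:boundinfinite} gives
\begin{equation}\label{eq:Ilower}
2I_v\geq m_v-2B_v \, .
\end{equation}
Sharper lower bounds for $I_v$ in terms of Voronoi moments are due to Autissier \cite{aut2}. What we need is a bound in the other direction.

\begin{lem}\label{lem:sup}
Let $\rho$ be an integrable function on $A_v^\an$ such that $\rho(z)+\frac\pi2\|z\|^2$ is plurisubharmonic on $\cc^g$. Assume that $\rho$ is invariant under translation by a vector $u\in\cc^g$. Then
\[ \int\sup_{a\in\rr}\rho(z+au)\,\rd\mu_v(z)\leq\int\rho\,\rd\mu_v+\frac\pi{12}\|u\|^2 \, . \]
\end{lem}

\begin{proof}
Let $\rho_\varepsilon$ be the convolution of $\rho$ with a radial mollifier of radius $\varepsilon$. It satisfies the same hypotheses and has the same integral, and $\rho\leq\rho_\varepsilon+\frac\pi2\varepsilon^2$. So we may assume that $\rho$ is smooth.

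Fix $z$ and consider $f(\zeta)=\rho(z+\zeta u)$ on the cylinder $\cc/\zz$, with coordinate $\zeta=a+ib$. The function $f$ is bounded with bounded derivatives, and $q=\Delta f+2\pi\|u\|^2$ is non-negative. Put
\[ K(a+ib)=\log\bigl|1-\ee^{2\pi ia-2\pi|b|}\bigr|=-\sum_{n\neq0}\frac{\ee^{2\pi ina-2\pi|nb|}}{2|n|} \, . \]
Comparing Fourier coefficients in the variable $a$ shows that
\[ f(\zeta)-\int_0^1f(\zeta+a)\,\rd a=\frac1{2\pi}(K*\Delta f)(\zeta)=\frac1{2\pi}(K*q)(\zeta) \, . \]
As $K(a+ib)\leq\log(1+\ee^{-2\pi|b|})$, we deduce that
\[ \sup_{a\in\rr}f(a)-\int_0^1f(a)\,\rd a\leq\frac1{2\pi}\int_{\cc/\zz}\log(1+\ee^{-2\pi|b|})\,q(a+ib)\,\rd a\,\rd b \, . \]
Now integrate over $z$. For each $\zeta$ the mean of $q(\zeta)$ is $2\pi\|u\|^2$, and we have $\int_\rr\log(1+\ee^{-2\pi|b|})\,\rd b=\pi/12$.
\end{proof}

\begin{prop}\label{prop:Iinfinite}
We have $2I_v\leq m_v+g^2$.
\end{prop}

\begin{proof}
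Let $\rho_0=\log(\|s\|_v/S_v)$. Let $\rho_j(z)$ be the maximum of $\rho_0$ on the image of $z+\rr u_1+\dots+\rr u_j$, which is compact. Then $\ee^{\rho_j}$ is continuous and $\rho_j+\frac\pi2\|z\|^2$ is plurisubharmonic. The function $\rho_{j-1}$ is invariant under translation by $u_j^*$, and $\rho_j(z)=\sup_a\rho_{j-1}(z+au_j^*)$. Applying Lemma~\ref{lem:sup} for $j=1,\dots,g$, we obtain
\[ \int\rho_g\,\rd\mu_v\leq-I_v+\frac\pi{12}\sum_j\ell_j^2 \, . \]
The maximum modulus of a Fourier series is at least the modulus of each coefficient. So \eqref{eq:theta} gives $\rho_g\geq\frac14\log\det(2Y)-\psi_v$. With \eqref{eq:ell} we conclude that
\[ 2I_v\leq m_v+\frac g2\log\frac g2+\frac\pi6\,g^2\leq m_v+g^2 \, . \qedhere \]
\end{proof}

\section{The Voronoi metric}\label{sec:metric}

Let $\Gb$ be the line bundle $L$ with the metrics
\[ \|\cdot\|_{G,v}=\ee^{\psi_v}\,\|\cdot\|_v \, ,\qquad v\in M(k) \, . \]
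At places of good reduction we have $\psi_v=0$. By Proposition~\ref{prop:MAfinite} and Lemma~\ref{lem:MAinfinite}, $\Gb$ is a semipositive adelic line bundle. Set $B_v=0$ for $v\in M(k)_0$, and put
\begin{equation}\label{eq:global}
\mathfrak m=\frac1{[k:\qq]}\sum_vm_v \, ,\qquad \mathfrak b=\frac1{[k:\qq]}\sum_vB_v \, ,\qquad \mathfrak a=\frac12\h_F^*(A)+\mathfrak b \, .
\end{equation}
Propositions~\ref{prop:boundfinite} and~\ref{prop:boundinfinite} and Theorem~\ref{thm:djs} give
\begin{equation}\label{eq:bounds}
\|s\|_{G,v}\leq S_v\ee^{B_v} \, ,\qquad\|\partial s\|_{G,v}\leq S_v\ee^{B_v}\|\partial\|_v \, ,\qquad \frac1{[k:\qq]}\sum_v\log(S_v\ee^{B_v})=\mathfrak a \, .
\end{equation}

\begin{prop}\label{prop:intersections}
The intersection numbers of $\Gb$ and $\Lb$ on $A$ satisfy
\[ \frac{\Gb^2\Lb^{g-1}}{g!}=-\Bigl(1+\frac1g\Bigr)\mathfrak m \, ,\qquad \frac{\Gb^3\Lb^{g-2}}{g!}\leq-\Bigl(\frac32+\frac2g+\frac1{4g}\Bigr)\mathfrak m \, . \]
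\end{prop}

\begin{proof}
For rational $t\in[0,1]$ the metric $\ee^{t\psi_v}\|\cdot\|_v$ is that of $t\Gb+(1-t)\Lb$. Expand its measure by multilinearity, and compare with \eqref{eq:defe} by means of Proposition~\ref{prop:MAfinite} or Lemma~\ref{lem:MAinfinite}. This gives
\[ \int_{A_v^\an}\psi_v\;c_1(\Gb)_v^j\,c_1(\Lb)_v^{g-j}=g!\,e_{j,v} \, , \]
where the $e_{j,v}$ are the numbers attached to $\varSigma_v$. The section $1$ of $\Gb-\Lb$ has norm $\ee^{\psi_v}$ at $v$. By the induction formula,
\[ \Gb^{j+1}\Lb^{g-j}-\Gb^j\Lb^{g+1-j}=-\frac{g!}{[k:\qq]}\sum_ve_{j,v} \, . \]
Since $\Lb^{g+1}=0$, the result follows from Corollary~\ref{cor:energies}.
\end{proof}

\section{The Gauss map}\label{sec:gauss}

Put $t_i=\partial_is\in H^0(\varTheta,L)$, with $\partial_1,\dots,\partial_g$ as in Lemma~\ref{lem:siegel}. These sections define the Gauss map of $\varTheta$, and their common zeros are its singular points. Choose a resolution $p\colon X\to\varTheta$ such that for each $j$ the subsheaf $N_j\subset p^*L$ generated by $t_1,\dots,t_j$ is invertible. We may assume that $k$ was taken large enough for $X$ to be defined over it. We usually omit $p^*$ from the notation. Put
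\[ d_j=\frac{N_j\cdot L^{g-2}}{g!} \, ,\qquad 1\leq j\leq g \, . \]

\subsection{Semistability of the tangent sheaf}
By a theorem of Ein and Lazarsfeld \cite[Theorem~1]{el}, the irreducible theta divisor $\varTheta$ is normal and has rational singularities. Being Gorenstein, it has canonical singularities. Its canonical bundle $L|_\varTheta$ is ample. Now the tangent sheaf of a complex projective variety with canonical singularities and ample canonical bundle is slope semistable with respect to that bundle. This is due to Enoki \cite{en}; see also \cite[Theorem~A]{gue}.

\begin{lem}\label{lem:degrees}
We have $d_1=0$, $d_g=1$, and $d_j\geq\frac{j-1}{g-1}$ for all $j$.
\end{lem}

\begin{proof}
The line bundle $N_1$ is trivial. The sheaves $N_g$ and $L$ agree over the smooth locus of $\varTheta$, whose complement has codimension at least two. This gives the first two claims.

The tangent sheaf of $\varTheta$ is the kernel of $(t_1,\dots,t_g)\colon\oo_\varTheta^g\to L|_\varTheta$. It has rank $g-1$ and degree $-g!$ with respect to $L$. It contains the kernel of $(t_1,\dots,t_j)\colon\oo_\varTheta^j\to L|_\varTheta$, which has rank $j-1$ and degree $-g!\,d_j$. The last claim now follows from semistability.
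\end{proof}

\subsection{A slope inequality}
Put $c_{i,v}=S_v\ee^{B_v}\|\partial_i\|_v$. By \eqref{eq:bounds} we have $\|t_i\|_{G,v}\leq c_{i,v}$, and the numbers
\[ \eta_i=\frac1{[k:\qq]}\sum_v\log c_{i,v}=\mathfrak a+\h(\partial_i) \]
satisfy $\eta_1\leq\dots\leq\eta_g$. The second inequality below is an adelic version of Xiao's lemma \cite[Lemma~2]{xi}. Related bounds for successive minima are due to Soul\'e \cite{so}.

\begin{prop}\label{prop:xiao}
We have
\[ \frac{\langle\Gb\,\Lb^{g-1}\,|\,\varTheta\rangle}{g!}\geq-\eta_1 \, ,\qquad \frac{\langle\Gb^2\Lb^{g-2}\,|\,\varTheta\rangle}{g!}\geq-\frac1{g-1}\sum_{j=1}^{g-1}(\eta_j+\eta_{j+1}) \, . \]
\end{prop}

\begin{proof}
The first inequality follows from \eqref{eq:small}, applied to $t_1$, because $\Lb$ is nef.

For the second one, we metrize $N_j$ by
\[ \|\cdot\|_{j,v}=\frac{\|\cdot\|_{G,v}}{\max_{i\leq j}\,c_{i,v}^{-1}\,\|t_i\|_{G,v}} \, . \]
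This is the pullback of a weighted Weil metric on $\oo(1)$ along the morphism $(t_1:\dots:t_j)\colon X\to\mathbb P^{j-1}$. We thus obtain semipositive adelic line bundles $\Nb_1,\dots,\Nb_g$, with $\|t_i\|_{j,v}\leq c_{i,v}$ for $i\leq j$. We also put $\Nb_{g+1}=\Gb$.

Let $D$ be a prime divisor on $X$ and let $j\leq g$. At least one of the sections $t_1,\dots,t_j$ of $N_j$ does not vanish on $D$. By \eqref{eq:small} and the nefness of $\Lb$,
\begin{equation}\label{eq:onD}
\langle\Nb_j\,\Lb^{g-2}\,|\,D\rangle\geq-\eta_j\,(L^{g-2}\cdot D) \, .
\end{equation}

For $1\leq j\leq g$ the inclusion $N_j\subset N_{j+1}$ is a section of $\Nb_{j+1}-\Nb_j$ of norm at most one at every place. Let $E_j$ be its divisor. Again by \eqref{eq:small},
\begin{equation}\label{eq:step}
\langle\Nb_{j+1}^2\Lb^{g-2}\,|\,X\rangle-\langle\Nb_j^2\Lb^{g-2}\,|\,X\rangle\geq\langle(\Nb_j+\Nb_{j+1})\,\Lb^{g-2}\,|\,E_j\rangle \, .
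\end{equation}
For $j<g$, the right-hand side is at least $-g!\,(\eta_j+\eta_{j+1})(d_{j+1}-d_j)$, by \eqref{eq:onD}. The divisor $E_g$ lies over the singular locus of $\varTheta$, so $p_*E_g=0$. The projection formula gives $L^{g-2}\cdot E_g=0$ and $\langle\Gb\,\Lb^{g-2}|\,E_g\rangle=0$. Hence for $j=g$ the right-hand side of \eqref{eq:step} is non-negative. Finally $\langle\Nb_1^2\Lb^{g-2}|\,X\rangle=0$, as $\Nb_1$ is pulled back from $\Spec k$. Adding up, we get
\[ \frac{\langle\Gb^2\Lb^{g-2}\,|\,\varTheta\rangle}{g!}\geq-\sum_{j=1}^{g-1}(\eta_j+\eta_{j+1})(d_{j+1}-d_j) \, . \]
For $1<j<g$ the coefficient of $d_j$ on the right is $\eta_{j+1}-\eta_{j-1}\geq0$. By Lemma~\ref{lem:degrees} we may therefore replace each $d_j$ by $(j-1)/(g-1)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}

We first combine the two inequalities of Proposition~\ref{prop:xiao} so that only the sum $\sigma=\eta_1+\dots+\eta_g$ remains. Put $\varepsilon=(g-2)/(g-1)^2$. Since $\eta_g\geq(\sigma-\eta_1)/(g-1)$, we have
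\[ \frac1{g-1}\sum_{j=1}^{g-1}(\eta_j+\eta_{j+1})+\varepsilon\,\eta_1=\frac{2\sigma-\eta_1-\eta_g}{g-1}+\varepsilon\,\eta_1\leq\frac{(2g-3)\,\sigma}{(g-1)^2}=(2+\varepsilon)\,\frac\sigma g \, . \]
By Lemma~\ref{lem:siegel},
\[ \frac\sigma g\leq\mathfrak a+\frac{\h_F^*(A)}g+\frac12\log g \, . \]
Applying \eqref{eq:small} to the section $s$ and using \eqref{eq:bounds}, we get
\[ \Gb^{j+1}\Lb^{g-j}\geq\langle\Gb^j\Lb^{g-j}\,|\,\varTheta\rangle-g!\,\mathfrak a \, ,\qquad j=1,2 \, . \]
Write $P=\frac32+\varepsilon+\frac{2+\varepsilon}g$. These inequalities and Proposition~\ref{prop:xiao} yield
\[ \begin{split}
\frac{\Gb^3\Lb^{g-2}+\varepsilon\,\Gb^2\Lb^{g-1}}{g!}&\geq-(3+2\varepsilon)\,\mathfrak a-(2+\varepsilon)\Bigl(\frac{\h_F^*(A)}g+\frac12\log g\Bigr)\\
&\geq-P\,\bigl(\h_F^*(A)+2\mathfrak b+\log g\bigr) \, .
\end{split} \]
By Proposition~\ref{prop:intersections}, the left-hand side is at most $-(P+\frac1{4g})\,\mathfrak m$. With $\varDelta=\h_F^*(A)-\mathfrak m$ we obtain
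\[ \mathfrak m\leq4gP\,(\varDelta+2\mathfrak b+\log g) \, . \]
We have $(g+1)\varepsilon\leq\frac98$, as this amounts to $(g-5)^2\geq0$. Hence $4gP=6g+8+4(g+1)\varepsilon\leq6g+\frac{25}2$. Since $\mathfrak m\geq0$, it follows that
\begin{equation}\label{eq:key}
\frac{\mathfrak m}{6g+\frac{25}2}\leq\varDelta+2\mathfrak b+\log g \, .
\end{equation}

It remains to absorb $\mathfrak b$. Concavity of the logarithm gives $\mathfrak b\leq g\log(10g+20\mathfrak m)$. We apply the inequality $\log x\leq\log x_0+x/x_0-1$ with $x_0=(24g)^3$. As $g\geq2$, this gives
\[ 2\mathfrak b+\log g\leq\frac{\mathfrak m}{345\,g^2}+6g\log(24g)+\log g\leq\frac{\mathfrak m}{345\,g^2}+12g^2 \, . \]
Moreover,
\[ \frac1{6g+\frac{25}2}-\frac1{6g+13}\geq\frac1{2(6g+13)^2}\geq\frac1{345\,g^2} \, . \]
So \eqref{eq:key} implies $\mathfrak m\leq(6g+13)(\varDelta+12g^2)$, and therefore
\[ \h_F^*(A)=\mathfrak m+\varDelta\leq(6g+14)(\varDelta+12g^2) \, . \]
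Finally, Theorem~\ref{thm:djs}, equation \eqref{eq:Ifinite} and Proposition~\ref{prop:Iinfinite} give $\varDelta\leq2g\,\h'_L(\varTheta)+g^2$. We conclude that
\[ \h_F^*(A)\leq(6g+14)\bigl(2g\,\h'_L(\varTheta)+13g^2\bigr)\leq4g(3g+7)\bigl(\h'_L(\varTheta)+7g\bigr) \, , \]
which is the assertion of Theorem~\ref{thm:A}. \qed

\section{Proof of Theorem~\ref{thm:B}}\label{sec:proofB}

We keep the resolution $X$ of Section~\ref{sec:gauss}, and write $d=g-1$ for its dimension. Let $\Hb_+$ and $\Hb_-$ be the pullbacks of $\Lb$ under the sum and the difference maps $X\times X\to A$. They are nef. The parallelogram law reads $\Hb_++\Hb_-=2\Lb_1+2\Lb_2$, where $\Lb_i$ is the pullback of $\Lb$ from the $i$-th factor.

\subsection{The angle function}
Fix $v\in M(k)_\infty$. Let $\omega$ be the curvature form of $\Lb$, and let $\mu=\omega^d/g!$, a probability measure on $X_v^\an$. The Gauss map is a morphism on $X$. So each $x\in X_v^\an$ determines a hyperplane in $\Lie(A_v^\an)$, with a unit normal $n_x$ that is unique up to a phase. The function
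\[ f(x,y)=|H(n_x,n_y)|^2 \]
on $X_v^\an\times X_v^\an$ is smooth. We write $\mathbb E$ for integration against $\mu\otimes\mu$, and $\tr$ for the trace of a $(1,1)$-form with respect to $\omega_0=c_1(\Lb_1+\Lb_2)_v$. The trace is defined almost everywhere.

\begin{lem}\label{lem:angle}
We have
\[ \mathbb E f=\frac1g \, ,\qquad\mathbb E\Bigl(f-\frac1g\Bigr)^2\geq\frac{g-1}{g^2(g+1)} \, ,\qquad\mathbb E\tr(\rd f\wedge\rd^cf)\leq\frac{2d}g \, . \]
\end{lem}

\begin{proof}
For a unit vector $u$, let $\alpha_u$ be the invariant $(d,d)$-form obtained by pulling back the volume form of $u^\perp$ along the orthogonal projection. It restricts to $|H(u,n_x)|^2\,\omega^d/d!$ on $X_v^\an$. As $\varTheta$ has class $\omega$, its integral over $X_v^\an$ is $\int_{A_v^\an}\omega\wedge\alpha_u=1$. Hence
\begin{equation}\label{eq:isotropy}
\int|H(u,n_x)|^2\,\rd\mu(x)=\frac1g \, ,
\end{equation}
which gives the first claim.

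The second claim is Welch's inequality \cite{we}. Indeed, let $T$ be the mean of the orthogonal projections onto the vectors $n_x\otimes n_x$. Then $T$ is a positive operator of trace one on a space of dimension $g(g+1)/2$, and $\mathbb Ef^2$ is the trace of $T^2$. So $\mathbb Ef^2\geq2/(g^2+g)$.

For the third claim, let $\gamma$ be the pullback of the Fubini--Study form along the Gauss map. It is semipositive, and $\int\gamma\wedge\omega^{d-1}=g!$ by Lemma~\ref{lem:degrees}. Fix $y$. Then $\sqrt f$ is the norm of a section of $N_g$ for a metric of curvature $\gamma$. It follows that, in the variable $x$,
\[ \rd\rd^c(f^2)=4\,\rd f\wedge\rd^cf-4f^2\gamma \, . \]
By Stokes' theorem,
\[ \int\rd_xf\wedge\rd_x^cf\wedge\omega^{d-1}=\int f^2\,\gamma\wedge\omega^{d-1}\leq\int f\,\gamma\wedge\omega^{d-1} \, . \]
By \eqref{eq:isotropy} the mean of the right-hand side over $y$ is $g!/g$. So the variable $x$ contributes at most $d/g$ to the mean trace, and the same holds for $y$.
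\end{proof}

Let $\omega_\pm$ be the curvature forms of $\Hb_\pm$ at $v$, and put $C=4^{d-1}(g!)^2$.

\begin{lem}\label{lem:forms}
We have
\[ \omega_+^{d+1}\omega_-^{d-1}=C\,\frac gd\,(1-f)\;\mu\otimes\mu \, ,\qquad\omega_+^d\,\omega_-^d=2C\,(1+f)\;\mu\otimes\mu \, , \]
and
\[ \int\rd f\wedge\rd^cf\wedge\omega_+^d\,\omega_-^{d-1}\leq\frac{4C}g \, . \]
\end{lem}

\begin{proof}
Work at a point $(x,y)$ where $\omega_0$ is positive, and let $c=\sqrt{f(x,y)}$. The orthogonal projection from one tangent hyperplane to the other has singular values $1,\dots,1,c$. Diagonalizing, we write $\omega_0=\theta_1+\dots+\theta_{2d}$ as a sum of semipositive forms of rank one, in such a way that $\omega_+$ and $\omega_-$ have the coefficients
\[ (2,\dots,2,\;0,\dots,0,\;1+c,\;1-c)\qquad\text{and}\qquad(0,\dots,0,\;2,\dots,2,\;1-c,\;1+c) \, . \]
Each run of equal entries has length $d-1$. We have $\theta_1\cdots\theta_{2d}=g^2\,\mu\otimes\mu$, and the two equalities follow by expanding.

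Next, the coefficient of $\prod_{j\neq i}\theta_j$ in $\omega_+^d\omega_-^{d-1}$ is $d!\,(d-1)!\,4^{d-1}$ times one of the numbers $\frac12(1-c^2)$, $1+c^2$, $1-c$, $1+c$. All of these are at most $2$. Hence every semipositive $(1,1)$-form $\beta$ satisfies
\[ \beta\wedge\omega_+^d\,\omega_-^{d-1}\leq\frac{2C}d\,\tr(\beta)\;\mu\otimes\mu \, . \]
We conclude by Lemma~\ref{lem:angle}.
\end{proof}

\subsection{The Hodge index theorem}
The arithmetic Hodge index theorem of Yuan and Zhang \cite[Theorem~1.3]{yz} states the following. On a normal projective variety of dimension $n$, let $\overline M$ be an integrable adelic $\qq$-line bundle, and let $\overline M_1,\dots,\overline M_{n-1}$ be nef ones whose underlying line bundles are big. If $M\cdot M_1\cdots M_{n-1}=0$, then $\overline M^2\,\overline M_1\cdots\overline M_{n-1}\leq0$.

Put
\[ \alpha=\frac g{2(g+1)} \, ,\qquad t=\frac g{2(g+1)^2} \, . \]
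By Lemma~\ref{lem:forms},
\begin{equation}\label{eq:density}
(\omega_+-\alpha\,\omega_-)\,\omega_+^d\,\omega_-^{d-1}=-\frac{2Cg^2}{g^2-1}\Bigl(f-\frac1g\Bigr)\,\mu\otimes\mu \, ,
\end{equation}
and this measure has total mass zero. Let $\overline M$ be $\Hb_+-\alpha\Hb_-$ with its metric multiplied by $\ee^{tf}$ at each complex embedding. We claim that
\begin{equation}\label{eq:hodge}
\overline M^2\,\Hb_+^d\,\Hb_-^{d-1}\leq0 \, .
\end{equation}
To see this, replace the last $2d-1$ factors $\Hb_\pm$ by $\Hb_\pm+\delta\Hb_\mp$, with $\delta>0$ rational. Their underlying line bundles are big. As $H_+^dH_-^d>0$, the orthogonality condition holds after replacing $\alpha$ by a rational number that tends to $\alpha$ as $\delta\to0$. Passing to the limit gives \eqref{eq:hodge}.

Write $a_j=\Hb_+^j\Hb_-^{2d+1-j}$. These numbers are non-negative. The left-hand side of \eqref{eq:hodge} is $a_{d+2}-2\alpha\,a_{d+1}+\alpha^2a_d$ plus the mean over $M(k)_\infty$ of
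\[ -2t\int f\,(\omega_+-\alpha\,\omega_-)\,\omega_+^d\,\omega_-^{d-1}-t^2\int\rd f\wedge\rd^cf\wedge\omega_+^d\,\omega_-^{d-1} \, . \]
By \eqref{eq:density} and Lemmas~\ref{lem:angle} and~\ref{lem:forms}, this expression is at least
\[ \frac{4Ct}{(g+1)^2}-\frac{4Ct^2}g=\frac{Cg}{(g+1)^4} \, . \]
Thus $2\alpha\,a_{d+1}\geq Cg/(g+1)^4$, that is, $a_{d+1}\geq C/(g+1)^3$.

On the other hand, the parallelogram law and \eqref{eq:defNT} give
\[ \binom{2d+1}d\,a_{d+1}\leq(2\Lb_1+2\Lb_2)^{2d+1}=2^{2d+2}\binom{2d+1}d\,g\,(g!)^2\,\h'_L(\varTheta) \, . \]
So $a_{d+1}\leq16\,C\,g\,\h'_L(\varTheta)$. Comparing the two bounds for $a_{d+1}$ proves Theorem~\ref{thm:B}. \qed

\section{Proof of Theorem~\ref{thm:C}}\label{sec:proofC}

Let $g$ be divisible by $8$, and let $\varLambda$ be the even unimodular lattice $D_g^+$. Its roots form an irreducible root system of rank $g$, so $\varLambda$ is not a non-trivial orthogonal sum.

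We first estimate the moment $m$ of $\rr^g/\varLambda$. The lattice $\varLambda$ is contained in the union of $\zz^g$ and $(\frac12+\zz)^g$. For a random point, the distances $\xi_1,\dots,\xi_g$ from its coordinates to $\zz$ are independent and uniform in $[0,\frac12]$. The squared distances to the two cosets are $\sum\xi_i^2$ and $\sum(\frac12-\xi_i)^2$. Both have mean $g/12$, and their difference $\sum(\xi_i-\frac14)$ has mean zero and variance $g/48$. Taking the mean of the smaller one, we find that
\begin{equation}\label{eq:Dn}
m\geq\frac g{12}-\frac12\sqrt{\frac g{48}} \, .
\end{equation}

Let $E$ be an elliptic curve over $\qq$ whose $j$-invariant is a large positive integer. Then $E$ has no complex multiplication and has potentially good reduction everywhere. Moreover $E(\cc)=\cc/(\zz+iy\zz)$, with $y\to\infty$ as $j\to\infty$. The classical formula for the Faltings height of an elliptic curve (see, for example, \cite[Section~1.4]{djs}) gives $\h_F(E)=\pi y/6+O(\log y)$.

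The abelian variety $A=E\otimes\varLambda\cong E^g$ carries a principal polarization over $\qq$, induced by the quadratic form of $\varLambda$. Since $\operatorname{End}(A_{\qbar})=\operatorname{End}(\varLambda)$, a decomposition of the polarized variety would split $\varLambda$ orthogonally. So $A$ is indecomposable.

At each complex embedding, $A$ has period matrix $iyQ$, with $Q$ a Gram matrix of the self-dual lattice $\varLambda$. For large $y$ this matrix satisfies \eqref{eq:ell}, and it gives $m_v=2\pi y\,m$. By Theorem~\ref{thm:djs}, \eqref{eq:Ilower} and \eqref{eq:Dn},
\[ 2g\,\h'_L(\varTheta)\leq\frac{\pi gy}6-2\pi y\,m+O(\log y)\leq\pi y\sqrt{\frac g{48}}+O(\log y) \, , \]
with implied constants depending on $g$. We divide by $2g\,\h_F(A)=\pi g^2y/3+O(\log y)$ and let $y$ tend to infinity. This gives $c_\infty(g)\leq\frac{\sqrt3}4\,g^{-3/2}$. \qed

\begin{thebibliography}{dJLS26}

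\bibitem[Aut06]{aut} P.~Autissier, \emph{Hauteur de Faltings et hauteur de N\'eron--Tate du diviseur th\^eta}, Compos. Math. \textbf{142} (2006), 1451--1458.

\bibitem[Aut13]{aut2} P.~Autissier, \emph{Un lemme matriciel effectif}, Math. Z. \textbf{273} (2013), 355--361.

\bibitem[CLT09]{clt} A.~Chambert-Loir and A.~Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier \textbf{59} (2009), 977--1014.

\bibitem[Cin11]{ci} Z.~Cinkir, \emph{Zhang's conjecture and the effective Bogomolov conjecture over function fields}, Invent. Math. \textbf{183} (2011), 517--562.

\bibitem[DP02]{dp02} S.~David and P.~Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es de vari\'et\'es ab\'eliennes II}, Comment. Math. Helv. \textbf{77} (2002), 639--700.

\bibitem[DP07]{dp07} S.~David and P.~Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des puissances des courbes elliptiques}, Int. Math. Res. Pap. (2007), rpm006.

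\bibitem[DGH21]{dgh} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. \textbf{194} (2021), 237--298.

\bibitem[EL97]{el} L.~Ein and R.~Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. \textbf{10} (1997), 243--258.

\bibitem[Eno88]{en} I.~Enoki, \emph{Stability and negativity for tangent sheaves of minimal K\"ahler spaces}, Geometry and analysis on manifolds, Lecture Notes in Math. 1339, Springer, 1988, 118--126.

\bibitem[GGK21]{ggk} Z.~Gao, T.~Ge and L.~K\"uhne, \emph{The uniform Mordell--Lang conjecture}, arXiv:2105.15085.

\bibitem[Gub10]{gu} W.~Gubler, \emph{Non-archimedean canonical measures on abelian varieties}, Compos. Math. \textbf{146} (2010), 683--730.

\bibitem[GS23]{gs} W.~Gubler and S.~Stadl\"oder, \emph{Monge--Amp\`ere measures for toric metrics on abelian varieties}, Publ. Math. Besan\c con Alg\`ebre Th\'eorie Nr. (2023), 49--84.

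\bibitem[Gue16]{gue} H.~Guenancia, \emph{Semistability of the tangent sheaf of singular varieties}, Algebr. Geom. \textbf{3} (2016), 508--542.

\bibitem[GMR05]{gmr} V.~Guruswami, D.~Micciancio and O.~Regev, \emph{The complexity of the covering radius problem}, Comput. Complexity \textbf{14} (2005), 90--121.

\bibitem[dJ18]{dj} R.~de~Jong, \emph{N\'eron--Tate heights of cycles on Jacobians}, J. Algebraic Geom. \textbf{27} (2018), 339--381.

\bibitem[dJLS26]{djls} R.~de~Jong, J.~Laga and F.~Shokrieh, \emph{On logarithmic equidistribution of torsion points on abelian varieties}, arXiv:2611.35871.

\bibitem[dJS22]{djs} R.~de~Jong and F.~Shokrieh, \emph{Faltings height and N\'eron--Tate height of a theta divisor}, Compos. Math. \textbf{158} (2022), 1--32.

\bibitem[K\"uh21]{ku} L.~K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem[LLY26]{lly} A.~Lin, F.~Lu and J.~W.~Yap, \emph{Uniform height gaps in arbitrary characteristics}, arXiv:2610.11905.

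\bibitem[Sou95]{so} C.~Soul\'e, \emph{Successive minima on arithmetic varieties}, Compositio Math. \textbf{96} (1995), 85--98.

\bibitem[Wel74]{we} L.~R.~Welch, \emph{Lower bounds on the maximum cross correlation of signals}, IEEE Trans. Inform. Theory \textbf{20} (1974), 397--399.

\bibitem[Wil22]{wi22} R.~Wilms, \emph{On arithmetic intersection numbers on self-products of curves}, J. Algebraic Geom. \textbf{31} (2022), 397--424.

\bibitem[Wil26]{wi26} R.~Wilms, \emph{A uniform lower bound for the Zhang--Kawazumi invariant and applications to the Bogomolov conjecture}, arXiv:2609.35736.

\bibitem[Xia87]{xi} G.~Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. \textbf{276} (1987), 449--466.

\bibitem[YYZ26]{yyz} J.~Yu, X.~Yuan and S.~Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, preprint, 2026.

\bibitem[Yua21]{yu} X.~Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.

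\bibitem[YZ17]{yz} X.~Yuan and S.-W.~Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. \textbf{367} (2017), 1123--1171.

\bibitem[Zha95a]{zhpos} S.-W.~Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. \textbf{8} (1995), 187--221.

\bibitem[Zha95b]{zhsmall} S.-W.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995), 281--300.

\bibitem[Zha10]{zhgs} S.-W.~Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. \textbf{179} (2010), 1--73.

\end{thebibliography}

\end{document}
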